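# Nichols algebras, intersection cohomology, and moments of quadratic $L$-functions over small fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Conrey–Farmer–Keating–Rubinstein–Snaith asymptotic for the $r$th moment of quadratic $L$-functions over $\mathbf F_q(x)$, with a power saving, whenever $\sqrt q$ exceeds the growth rate of an explicit Nichols algebra. This rate is less than $2^r$ for every $r$. For example, we obtain the fifth moment for all odd $q\ge103$ and the sixth for all odd $q\ge593$. For larger $q$ we prove the same asymptotic with the discriminant $d$ confined to any interval of length $|d|^\varepsilon$.

## 1. Introduction

### 1.1. Summary of results

**1.1.1.** Fix a power $q$ of an odd prime $p$, and an integer $r\ge1$. Let $n=2g+1$, and let $\mathscr P_n$ be the set of monic squarefree polynomials of degree $n$ in $\mathbf F_q[x]$. For $d\in\mathscr P_n$ put $\chi_d(m)=(\frac dm)$ and
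$$\mathcal L(u,\chi_d)=\sum_{m\text{ monic}}\chi_d(m)u^{\deg m},\qquad \Lambda_d(t)=\prod_{i=1}^r\mathcal L(q^{-1/2}t_i,\chi_d).$$
Thus $\Lambda_d(1,\dots,1)=L(\frac12,\chi_d)^r$. We write $\mathcal Q(t;g)$ for the main term predicted in [CFKRS, AK], recalled in §4.3.1. Its value at $t=(1,\dots,1)$ is a polynomial $Q_r(n)$ of degree $r(r+1)/2$.

**1.1.2. Conjecture** (Conrey–Farmer–Keating–Rubinstein–Snaith). *For all $q$ and $r$,*
$$q^{-n}\sum_{d\in\mathscr P_n}L(\tfrac12,\chi_d)^r=Q_r(n)+o(1).$$

**1.1.3.** Bergström–Diaconu–Petersen–Westerland [BDPW], together with Miller–Patzt–Petersen–Randal-Williams [MPPRW], proved this for $q>4^{34(r+1)}$. Our first aim is to lower that threshold.

Let $\widetilde V_n$ be the unreduced Burau representation of the braid group $\beta_n$ at $-1$. For $w\in\Sigma_n$, let $\tilde w\in\beta_n$ be the positive lift of a reduced expression. Define
$$b_n=\operatorname{rank}\Big(\sum_{w\in\Sigma_n}\operatorname{sgn}(w)\,\tilde w\ \Big|\ (\wedge\widetilde V_n)^{\otimes r}\Big),\qquad \gamma_r=\max\big(1,\lim_{n\to\infty} b_n^{1/n}\big).$$
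The numbers $b_n$ are the graded dimensions of a Nichols algebra. Trivially $\gamma_r\le2^r$.

**1.1.4. Theorem.** *Suppose that $q>\gamma_r^2$. There is $\delta>0$ such that, uniformly for $|t_1|=\dots=|t_r|=1$,*
$$q^{-n}\sum_{d\in\mathscr P_n}\Lambda_d(t)=\mathcal Q(t;g)+O(q^{-\delta n}).$$

**1.1.5. Theorem.** *Let*
$$Z_r(\xi)=\sum_{n\ge0}\xi^n\prod_{1\le i\le j\le r}\frac{n+i+j-1}{i+j-1}.$$

1. *If $0<\xi_0<1$ and $Z_r(-\xi)$ has no zero on $[0,\xi_0]$, then $\gamma_r<1/\xi_0$.*
2. *For all $r$ one has $\gamma_r^2\le4^r-\binom{2r+1}r$. Moreover $\limsup_r\gamma_r^2/4^r\le(11/12)^{2/3}$.*
3. *If $r\le4$ then $\gamma_r=1$.*

**1.1.6.** Conjecture 1.1.2 therefore holds with a power saving in the following ranges.

| $r$ | $\le4$ | $5$ | $6$ | $7$ | $8$ |
|---|---|---|---|---|---|
| range of odd $q$ | all | $q\ge103$ | $q\ge593$ | $q\ge3037$ | $q\ge14593$ |
| trivial bound $4^r$ for $\gamma_r^2$ | | $1024$ | $4096$ | $16384$ | $65536$ |

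For $r=5$ the threshold of [BDPW, MPPRW] is $4^{204}$.

**1.1.7.** Our second aim is to shrink the family. An *interval of length $q^h$* is a set $\{d_0+f:\deg f<h\}$, with $d_0$ monic of degree $n$ and $1\le h\le n$.

**1.1.8. Theorem.** *For every odd $q$, every odd $n\ge3$, every interval $I$ of length $q^h$, and $|t_i|=1$,*
$$\Big|q^{-h}\sum_{d\in I\cap\mathscr P_n}\Lambda_d(t)-q^{-n}\sum_{d\in\mathscr P_n}\Lambda_d(t)\Big|\le12\,n^{2r}\,2^{(5r+10)n}\,q^{-(h-\lceil h/p\rceil-1)/2}.$$

**1.1.9. Corollary.** *Let $0<\varepsilon\le1$ and $q>2^{15(r+2)/\varepsilon}$. There is $\delta>0$ such that*
$$q^{-h}\sum_{d\in I\cap\mathscr P_n}L(\tfrac12,\chi_d)^r=Q_r(n)+O(q^{-\delta n}),$$
*uniformly over all intervals $I$ of length $q^h$ with $h\ge\varepsilon n$.*

This follows from Theorems 1.1.4 and 1.1.8, since $1-1/p\ge2/3$.

**1.1.10. Remark.** We do not prove Conjecture 1.1.2 in full. Our threshold is still exponential in $r$, and the gain over $4^r$ that we establish is a bounded factor as $r\to\infty$. The proof replaces each Frobenius eigenvalue by its absolute value. We expect that a threshold independent of $r$ would require cancellation among these eigenvalues.

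### 1.2. Earlier work

**1.2.1.** Analytic methods give the asymptotic for $r\le3$ and its three leading terms for $r=4$; see [Flo] and the references there. Diaconu–Paşol–Popa [DPP] evaluated a weighted fourth moment that includes non-squarefree $d$. The strategy of treating a weighted moment first and then sieving goes back, for the third moment, to Diaconu [Dia].

**1.2.2.** Our weights are those of Diaconu–Paşol [DP], which Sawin [Saw2] realized as traces on intersection complexes. The link between such complexes and Nichols algebras is due to Bezrukavnikov–Finkelberg–Schechtman [BFS] and Kapranov–Schechtman [KS]. Sawin–Whitehead [SW] applied it to multiple Dirichlet series. Braided vector spaces have also been used to bound arithmetic sums in [ETW, Ma].

Section 2.2 adapts the Lyndon word bases of Kharchenko [Kha] and Ufer [Ufe]. Theorem 1.1.8 is modelled on Sawin's theorem for the divisor function [Saw1], from which we take the use of the derivative to bound the bad locus.

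### 1.3. Outline of arguments

**1.3.1.** The moment is a combination of sums of symplectic characters $s_{\langle\lambda\rangle}$ over $\mathscr P_n$. Small $\lambda$ give the main term. For large $\lambda$ we extend the character to all monic polynomials by intersection cohomology.

The resulting Betti numbers are controlled by a Nichols algebra, so they grow like $\gamma_r^n$, although the local systems have rank up to about $2^{rn}$. The theorem of [MPPRW] removes the top degrees. This gives a power saving for the extended sum, also over multiples of $v^2$ when $v$ is small. The extended function has an Euler product, so the Lindelöf bound handles large $v$. A sieve then returns us to $\mathscr P_n$.

Section 5 is independent of this argument.

### 1.4. Conventions

**1.4.1.** Let $X_n\cong\mathbf A^n$ be the space of monic polynomials of degree $n$, and $\mathrm{Conf}_n$ the squarefree locus. For a local system $E$ on $\mathrm{Conf}_n$, the intersection complex $\mathrm{IC}(E)$ is normalized to restrict to $E$ in degree $0$. We identify $\overline{\mathbf Q}_\ell$ with $\mathbf C$.

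The irreducible representation of $\mathrm{Sp}(2g)$ of highest weight $\lambda$ is $V_\lambda$, and the standard one is $V$. The length of $\lambda$ is $l(\lambda)$ and its conjugate is $\lambda'$. Implied constants may depend on $q$ and $r$.

## 2. The Nichols algebra

### 2.1. The braiding

**2.1.1.** Let $U$ have basis $u_0<u_1$. For $\theta\in\mathbf C^\times$, let $R_\theta$ be the Hecke braiding on $U\otimes U$. It fixes $u_0u_0$ and $u_1u_1$, and
$$R_\theta(u_1u_0)=u_0u_1,\qquad R_\theta(u_0u_1)=\theta\,u_1u_0+(1-\theta)\,u_0u_1.$$
Give $W=U^{\otimes r}$ the braiding $\sigma=R_{-1}^{\otimes r}$. Its basis $\{0,1\}^r$ is our alphabet, ordered lexicographically.

Send the word with $u_1$ in positions $i_1<\dots<i_k$ to $e_{i_1}\wedge\dots\wedge e_{i_k}$. This identifies $U^{\otimes n}$ with $\wedge\widetilde V_n$, so $W^{\otimes n}=(\wedge\widetilde V_n)^{\otimes r}$. For odd $n$ we have $\widetilde V_n=V\oplus\mathbf C$. Hence $(\wedge V)^{\otimes r}$, and each $V_\lambda$ with $\lambda_1\le r$, is a direct summand of $W^{\otimes n}$.

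**2.1.2.** The *Nichols algebra* $B(c)$ of a braiding $c$ is the quotient of the tensor algebra by the kernels of the operators $\sum_{w\in\Sigma_n}\tilde w$. Put $B=B(-\sigma)$, so that $\dim B_n=b_n$. Since $B$ is generated in degree one, $b_{m+n}\le b_mb_n$. So the limit in §1.1.3 exists and is at most $b_n^{1/n}$ for each $n\ge1$.

Transposing $c$ transposes the operator, and inverting $c$ multiplies it by the inverse half twist. Neither changes its rank.

**2.1.3.** Call $c$ *triangular* if, for all letters $v$ and $w$,
$$c(v\otimes w)\in\pm\,w\otimes v+\sum_{w'<w}w'\otimes W.$$
By §2.1.1, $-\sigma$ and its transpose are triangular. Their inverses are triangular for the opposite order.

### 2.2. A bound on Tor

**2.2.1.** Set
$$\Pi(\xi,z)=\prod_{j\ge1}(1-z\xi^j)^{-b_j}.$$
This converges for $0<\xi<1/\gamma_r$ and $0<z<1/\xi$.

**2.2.2. Proposition.** *Let $A$ be the Nichols algebra of any of the four braidings in §2.1.3. Then, coefficientwise,*
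$$\sum_{k,n}\dim\operatorname{Tor}^A_{k,n}(\mathbf C,\mathbf C)\,z^k\xi^n\le\Pi(\xi,z).$$

*Proof.* The graded dual $A^\vee$ is the subalgebra generated by the letters in the quantum shuffle algebra of the transposed braiding. Order words lexicographically. Call a word *good* if it is the largest word occurring in some homogeneous element of $A^\vee$.

The good words form a basis of $A$, and every other word is a combination of larger words. So subwords of good words are good. Also, $A$ has a filtration whose associated graded is the monomial algebra $A'$ with basis the good words.

By triangularity and induction on length, a shuffle braid sends a pair of words to $\pm$ the shuffled word, plus smaller words. Each word is uniquely $w_1^{m_1}\cdots w_s^{m_s}$ with $w_1>\dots>w_s$ Lyndon words. By Radford's theorem [Reu, Theorem 6.1], it is the largest shuffle of its Lyndon factors, and it arises only by permuting equal factors. This has two consequences.

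- If every $w_i^{m_i}$ is good, then $w_1^{m_1}\cdots w_s^{m_s}$ is good.
- For $w$ Lyndon, the coefficient of $w^{m+2}$ in the shuffle product of $w^2$ and $w^m$ is the Gaussian binomial $\binom{m+2}{2}$ evaluated at $1$ or $-1$. This is nonzero. So if $w^2$ is good, all powers of $w$ are good.

Thus $A'$ is generated by the good Lyndon words. If $v<w$ are Lyndon then so is $vw$, so their product in $A'$ is a generator or zero. Filter $A'$ by the number of generators. In the associated graded $A''$ we have $x_vx_w=0$ for $v<w$, and $x_w^2=0$ when $w^2$ is not good. By the two points above, the algebra defined by these relations has the same Hilbert series as $A'$. So it equals $A''$.

For a quadratic monomial algebra, $\operatorname{Tor}_k$ has a basis of sequences of $k$ generators in which each consecutive product is zero [PP, Chapter 2]. Here such sequences are nondecreasing, and there are at most $b_j$ generators of degree $j$. Finally, passing to an associated graded algebra can only increase the dimensions of Tor. ∎

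### 2.3. Growth

**2.3.1.** *Proof of Theorem 1.1.5(1) and the first half of (2).* The quadratic relations of $B$ are the vectors fixed by $\sigma$. For letters $v,w$, write $v\preceq w$ if $v_1+\dots+v_i\le w_1+\dots+w_i$ for all $i$. We claim that $vw$ is then the smallest word in some relation.

Positions where $v$ and $w$ agree are fixed by $R_{-1}$. Each other position carries $\mathsf a=u_0u_1$ or $\mathsf b=u_1u_0$. On $\langle\mathsf a,\mathsf b\rangle$, the operator $R_{-1}$ has determinant $1$ and fixes $\mathsf a-\mathsf b$.

Since $v\preceq w$, we can match each $\mathsf b$ with a distinct earlier $\mathsf a$. Put $\mathsf a\otimes\mathsf b-\mathsf b\otimes\mathsf a$ on each matched pair and $\mathsf a-\mathsf b$ on each unmatched position. The product is fixed by $\sigma$, and its smallest word is $vw$. This proves the claim.

Hence $B$ is spanned by the words with no consecutive letters $v\preceq w$. By inclusion–exclusion, their generating series is the reciprocal of $\sum_n z_n(-\xi)^n$, where $z_n$ counts chains $v^1\preceq\dots\preceq v^n$.

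Read each letter as the column listing the positions of its ones. Chains then become semistandard tableaux with entries at most $r$ and at most $n$ columns. By the Bender–Knuth formula [Mac, I.5, Example 19], $\sum z_n\xi^n=Z_r(\xi)$.

The series $1/Z_r(-\xi)$ has nonnegative coefficients, so its radius of convergence is a singular point. This proves (1). Also $b_2\le4^r-z_2=4^r-\binom{2r+1}r$, which gives the first half of (2). ∎

**2.3.2.** For instance,
$$(1-\xi)^{16}Z_5(\xi)=1+16\xi+70\xi^2+112\xi^3+70\xi^4+16\xi^5+\xi^6.$$
The zeros of $Z_5(-\xi)$ satisfy $y^3-16y^2+67y-80=0$ with $y=\xi+\xi^{-1}$. The largest root is $y=10.200\ldots$, so $\gamma_5<10.11$. Evaluating $Z_r(-\xi)$ for $r=6,7,8$ gives $\gamma_6<24.3$, $\gamma_7<55.1$ and $\gamma_8<120.8$. These are the bounds used in §1.1.6.

**2.3.3.** *Proof of Theorem 1.1.5(3).* The operator $R_\theta$ acts by $1$ on $S_\theta=\langle u_0u_0,\,u_1u_1,\,u_0u_1+\theta u_1u_0\rangle$, and by $-\theta$ on $L=\langle u_0u_1-u_1u_0\rangle$. So $c_\theta=\theta^{-1}R_\theta^{\otimes r}$ acts by $-1$ on
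$$N_\theta=\sum_iS_\theta^{\otimes(i-1)}\otimes L\otimes S_\theta^{\otimes(r-i)}.$$
Since $c_{-1}=-\sigma$, semicontinuity gives, for generic $\theta$,
$$b_n\le\dim B(c_\theta)_n\le\dim\big(T(W)/(N_\theta)\big)_n\le\dim\big(T(W)/(N_1)\big)_n.$$
As $N_1\subset\wedge^2W$, the last algebra is the enveloping algebra of a graded Lie algebra $\mathfrak l$.

Let $e_i$ be the operator $u_0\mapsto u_1$ in the $i$th factor. These preserve $N_1$, so they act on $\mathfrak l$ by commuting derivations. The semidirect product is generated by the $e_i$ and $e_0=u_0^{\otimes r}$. These generators satisfy the Serre relations for the star with $r$ leaves.

By the Gabber–Kac theorem [Kac, Theorem 9.11], the semidirect product is a quotient of the positive part of the corresponding Kac–Moody algebra. For $r\le4$ the type is $A_2$, $A_3$, $D_4$ or $D_4^{(1)}$. So $\dim\mathfrak l_n$ is bounded, and the enveloping algebra grows subexponentially. ∎

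## 3. Intersection cohomology

### 3.1. Betti numbers

**3.1.1.** We work over $\mathbf C$ until §3.3. Put $K_n=\mathrm{IC}(W^{\otimes n})$, and let $X_n^{\mathbf R}$ be the set of polynomials with only real roots. We use the following facts from [KS, §§2–3], in particular Theorems 3.3.1 and 3.3.3 and Corollary 3.3.5 there.

**3.1.2. Theorem** (Kapranov–Schechtman).

1. *On polynomials having $n_1,\dots,n_s$ roots in disjoint discs, $K_n$ is the external product of the $K_{n_i}$.*
2. *The stalk $\mathcal H^{n-k}(K_n)_{x^n}$ is $\operatorname{Tor}^B_{k,n}(\mathbf C,\mathbf C)$. Dually, $H_c^{n+k}(X_n,K_n)$ is dual to the corresponding Tor group for the dual braiding.*
3. *The cohomology $H_c^\bullet(X_n^{\mathbf R},K_n)$ is concentrated in degree $n$ and has dimension $b_n$.*

A change of orientation conventions replaces the braiding by one of the four in §2.1.3, so it does not affect our estimates. We write $\tau_{k,n}$ for the dimension of the stalk in (2), and $\tau_n=\sum_k\tau_{k,n}$.

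**3.1.3. Proposition.** *Let $S\subset\mathbf C$ be finite, and let $X_n^S$ be the set of polynomials with a multiple root at each point of $S$. For $z>\gamma_r$ and $0<\xi<1/z$,*
$$\sum_{n,k}\dim H_c^{n+k}(X_n^S,K_n)\,z^k\xi^n\le\Pi(\xi,z)\,\Pi(\xi,1)^{2|S|}.$$

*Proof.* Draw disjoint open rays from the points of $S$ to infinity. Let $D$ be the complement of $S$ and the rays; it is a topological disc. Partition $X_n^S$ according to the number of roots at each point of $S$, on each ray, and in $D$.

Shrinking these sets away from one another is an isotopy that preserves multiplicities. So by Theorem 3.1.2(1), the restriction of $K_n$ to each piece is an external product. By Theorem 3.1.2 and Proposition 2.2.2, the factors contribute as follows.

- The disc contributes at most $\Pi(\xi,z)$.
- Each point contributes at most $\Pi(\xi,z^{-1})\le\Pi(\xi,1)$.
- Each ray contributes $\sum_j b_j\xi^j\le\Pi(\xi,1)$.

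The excision sequences give the result. ∎

**3.1.4.** *Proof of the second half of Theorem 1.1.5(2).* The series $\sum b_n\xi^n$ and $\sum(-1)^k\tau_{k,n}\xi^n$ are reciprocal, and $\tau_{3,3}\le2^r\tau_{2,2}$. Hence
$$b_3=8^r-2^{r+1}\tau_{2,2}+\tau_{3,3}-\tau_{2,3}\le8^r-\tau_{2,3}.$$
The stalk $\mathcal H^1(K_3)_{x^3}$ consists of the classes in $H^1(\beta_3,W^{\otimes3})$ that vanish on a standard generator. So it contains the parabolic cohomology of $\mathrm{SL}_2(\mathbf Z)$ with these coefficients.

By Eichler–Shimura, each summand $\operatorname{Sym}^kV$ with $k$ even contributes $(k+1)/6+O(1)$. There are $2^r\binom{2r+1}r=o(8^r)$ irreducible summands in total. The element $-1$ has trace zero, so those with $k$ even make up half the dimension. Therefore $b_3\le(\frac{11}{12}+o(1))8^r$, and §2.1.2 finishes the proof. ∎

### 3.2. Vanishing

**3.2.1.** By [MPPRW, Theorem 1.4 and Proposition 1.5], the stabilization map $H_i(\beta_N,V_\mu)\to H_i(\beta_{N+1},V_\mu)$ is an isomorphism for $i\le(N-35)/34$. The coefficients vanish for $N\le2l(\mu)-1$. Consequently, for all odd $N$,
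$$H_i(\beta_N,V_\mu)=0\qquad\text{for }i\le(l(\mu)-18)/17.\tag{1}$$

**3.2.2.** Call a representation of $\beta_N$ *$l$-long* if $l\le N$ and, for each odd $N'\le N$, its restriction to $\beta_{N'}$ is a direct sum of representations $V_\mu$ with $l(\mu)\ge l-(N-N')$. Its restriction to $\beta_{N-j}$ is then $(l-j)$-long.

Branching from $\mathrm{Sp}(2g)$ to $\mathrm{Sp}(2g-2)$ lowers lengths by at most two. Hence $V_\lambda$ is $l(\lambda)$-long. The image of $\beta_{2g+1}$ is Zariski dense in $\mathrm{Sp}(2g)$ [A'C], so the $V_\mu$ remain irreducible and pairwise distinct on braid groups.

**3.2.3. Lemma.** *Let $S\subset\mathbf C$ be finite, and let $D$ be as in Proposition 3.1.3. Let $E$ be a local system on $\mathrm{Conf}_N(\mathbf C\setminus S)$ whose restriction to $\mathrm{Conf}_N(D)$ is $l$-long. Then $H_c^{2N-i}(\mathrm{Conf}_N(\mathbf C\setminus S),E)=0$ for $i\le(l-19)/17$.*

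*Proof.* By Poincaré duality this group is $H_i$. The locus with $j$ points on the rays is a union of copies of $\mathbf R^j\times\mathrm{Conf}_{N-j}(D)$. So $H_i$ vanishes provided that
$$H_{i-j}(\beta_{N-j},E)=0\quad\text{for all }j\ge0.\tag{2}$$
Since $i-j\le(l-j-19)/17$, this reduces the lemma to the case $S=\varnothing$.

For that case we use induction on $N$. If $N=0$ the range is empty, and if $N$ is odd we apply (1).

If $N$ is even, distinguish one of the points. By transfer, $H_i(\beta_N,E)$ is a summand of $H_i(\mathrm{Conf}_{N-1}(\mathbf C\setminus0),E)$. Apply criterion (2) to this space. The term $j=0$ vanishes by (1), as $N-1$ is odd and the restriction is $(l-1)$-long. The terms $j\ge1$ vanish by induction. ∎

**3.2.4. Proposition.** *For odd $n$ and finite $S$,*
$$H_c^{2n-i}(X_n^S,\mathrm{IC}(V_\lambda))=0\qquad\text{for }i\le(l(\lambda)-19)/17.$$

*Proof.* The *powerful part* of $d$ is the factor that collects its multiple roots, with their multiplicities. Stratify $X_n^S$ by these multiplicities. Consider a stratum on which the powerful part has degree $k$ and $s\le k/2$ distinct roots.

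This stratum maps to a variety of powerful parts, of dimension at most $s$. The fibres are $\mathrm{Conf}_{n-k}(\mathbf C\setminus S')$, where $S'$ is the set of multiple roots. The cohomology sheaves of $\mathrm{IC}(V_\lambda)$ are local systems on the stratum. By the support condition they vanish above degree $k-s$.

We claim that on each fibre they are $(l(\lambda)-k)$-long. Place an odd number $N'$ of the simple roots in a disc disjoint from small discs around the other roots. The braid groups of these discs commute. So $V_\lambda$ restricts to $\bigoplus_\mu V_\mu\boxtimes E_\mu$, with $l(\mu)\ge l(\lambda)-(n-N')$. The intersection complex restricts to $\bigoplus_\mu V_\mu\boxtimes\mathrm{IC}(E_\mu)$, which proves the claim.

By Lemma 3.2.3, a nonzero contribution to $H_c^{2n-i}$ requires
$$2n-i\le2s+(k-s)+2(n-k)-e\quad\text{for some }e>(l(\lambda)-k-19)/17.$$
Then $i\ge k/2+e>(l(\lambda)-19)/17$. ∎

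### 3.3. Reduction modulo $p$

**3.3.1. Lemma.** *Let $E$ be associated to a representation of $\mathrm{Sp}(2g)$. The dimensions of the stalk cohomology of $\mathrm{IC}(E)$ at a polynomial of given multiplicity type, and of the groups $H_c^j(X_n^S,\mathrm{IC}(E))$ for given $|S|$, are the same over $\overline{\mathbf F}_q$ as over $\mathbf C$.*

*Proof.* This is the usual tame specialization argument; compare [BBD, §6.1]. Lift $S$ to the Witt ring $\mathcal O$ of $\overline{\mathbf F}_q$. The sheaf $E$ extends over $\mathcal O$, since $p$ is odd. We may order the roots and take $\Sigma_n$-invariants at the end.

Stratify $\mathbf A^n_{\mathcal O}$ by the hyperplanes $y_i=y_j$ and $y_i=y$, for $y\in S$. The lattice of flats is the same in both fibres. Each stratum has a wonderful compactification, smooth and proper over $\mathcal O$, whose boundary is a relative normal crossing divisor. By Abhyankar's lemma, lisse sheaves on the stratum are tame along this divisor. So their compactly supported cohomology is the same in both fibres. Their direct images to the compactification commute with base change and are lisse along the boundary strata.

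Each boundary stratum over $\mathbf A^n$ is the product of a stratum with complements of projective arrangements, and these have compactifications of the same kind. Hence the direct images to $\mathbf A^n_{\mathcal O}$ also commute with base change and are lisse along strata.

Deligne's formula for the intersection complex, by iterated direct image and truncation, therefore gives a complex over $\mathcal O$ that is lisse along strata and restricts to $\mathrm{IC}(E)$ in both fibres. Both assertions follow. ∎

## 4. Point counting

### 4.1. An Euler product

**4.1.1.** Now work over $\mathbf F_q$, with $n$ odd. Let $\mathbb V$ be the first cohomology of the curves $y^2=d(x)$, twisted to have weight zero. Let $F_\lambda(d)$ be the trace of Frobenius on $\mathrm{IC}(\mathbb V_\lambda)_d$, and put
$$\Lambda_d^*(t)=\sum_{a\in\mathbf N^r}(-1)^{|a|}\,t^a\operatorname{Tr}\Big(\mathrm{Frob}\ \Big|\ \mathrm{IC}\big(\textstyle\bigotimes_i\wedge^{a_i}\mathbb V\big)_d\Big).$$
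For squarefree $d$ this is $\Lambda_d(t)$. These complexes are pure of weight zero [BBD]. So the eigenvalues on their stalks, and on $H_c^\bullet$ of any subvariety, have absolute value at most $q^{j/2}$ in degree $j$ [Del].

For $\lambda_1\le r$ we have the identity [FH, §24.2]
$$s_{\langle\lambda\rangle}=\det\big(e_{\lambda_i'-i+j}-e_{\lambda_i'-i-j}\big)_{1\le i,j\le r}.\tag{3}$$
Thus $F_\lambda(d)$ is a signed sum of at most $2^rr!$ coefficients of $\Lambda_d^*$, each of total degree at most $|\lambda|$.

**4.1.2. Proposition.** *Let $d=d_0d_1^2$ be monic of odd degree, with $d_0$ squarefree. For $|t_i|=1$,*
$$|\Lambda_d^*(t)|\le|\Lambda_{d_0}(t)|\prod_{P^k\|d,\ k\ge2}2^r\tau_k\,|P|^{k/2-1}.$$

*Proof.* (i) Let $Y_a=\prod_iX_{a_i}$, and write $\operatorname{Res}(m,d)=\prod_{m(y)=0}d(y)$. As in [Saw2], let $M$ be the intersection complex on $X_n\times Y_a$ of the quadratic Kummer sheaf of $\prod_i\operatorname{Res}(m_i,d)$. Here $n$ may have either parity. Let $H(d;m)$ be its trace function. Working over $\mathbf F_Q$, put
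$$G_{k,Q}(t)=\sum_aH(x^k;x^{a_1},\dots,x^{a_r})\,Q^{-|a|/2}t^a.$$
Then $G_{0,Q}=\prod_i(1-Q^{-1/2}t_i)^{-1}$. When $k=1$ the nonconstant resultants are independent coordinates. So $M$ is an extension by zero, and $G_{1,Q}=1$.

By Hensel's lemma, étale locally near $(d;m)$, all the polynomials split into factors belonging to the individual roots $y$. The resultant is the product of the local resultants and a unit. The value of this unit is $\prod_yc_y^{\operatorname{ord}_y(m_1\cdots m_r)}$, where $c_y$ is the leading Taylor coefficient of $d$ at $y$.

Intersection complexes commute with étale pullback and external products. Grouping conjugate roots therefore gives
$$\sum_mH(d;m)\prod_i(q^{-1/2}t_i)^{\deg m_i}=\prod_PG_{\operatorname{ord}_Pd,\,|P|}(\epsilon_P\,t^{\deg P}).\tag{4}$$
Here $\epsilon_P=\pm1$ is the quadratic character of $c_y\in\mathbf F_{|P|}$, for $y$ a root of $P$.

(ii) We show that for odd $n$ the left side of (4) is $\Lambda_d^*(t)$. Let $\pi\colon X_n\times Y_a\to X_n$ be the projection. Let $j$ denote the affine open immersion of the locus where $d$ is squarefree.

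On that locus $M$ is an extension by zero, by (i). The Künneth formula then identifies $R\pi_!M$ with $\bigotimes_i\wedge^{a_i}\mathbb V\,[-|a|]$, up to the twist.

Compactify $Y_a$ by allowing roots of the $m_i$ at infinity. Near the boundary, each of $j_!j^*M$, $M$ and $Rj_*j^*M$ is an external product. One factor is the Kummer sheaf of the product of the $n$th powers of the boundary coordinates. Since $n$ is odd, $R\pi_!=R\pi_*$ on all three complexes.

As $\pi$ is affine, $R\pi_!$ is left and $R\pi_*$ is right exact for the perverse t-structure. So, after a shift, $R\pi_!M$ is perverse, it is a quotient of the $j_!$-extension of its restriction, and it is a subobject of the $Rj_*$-extension. Hence it is the intersection complex, and the trace formula proves the claim.

(iii) Apply (4) over $\mathbf F_Q$ to $x^k$ for odd $k$, and to $x^k(x+1)$ for even $k$. The $L$-function of a linear polynomial is $1$, so
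$$G_{k,Q}=\Lambda^*_{x^k}\quad(k\text{ odd}),\qquad G_{k,Q}/G_{0,Q}=\Lambda^*_{x^k(x+1)}\quad(k\text{ even}).$$
Call this polynomial $C_{k,Q}$. When $\operatorname{ord}_Pd$ is even we have $\epsilon_P=\chi_{d_0}(P)$. So (4) becomes
$$\Lambda_d^*(t)=\Lambda_{d_0}(t)\prod_{P^k\|d,\ k\ge2}C_{k,|P|}(\pm t^{\deg P}).$$

By §2.1.1, Theorem 3.1.2 and Lemma 3.3.1, on the unit torus we have $|C_{k,Q}|\le2^r\sum_j\tau_{j,k}Q^{(k-j)/2}$. For $k\ge2$ only the terms $j\ge2$ occur, because $B$ is generated in degree one. ∎

**4.1.3. Lemma.** *Uniformly for squarefree $d_0$ of odd degree at most $n$, and $|t_i|=1$, one has $|\Lambda_{d_0}(t)|\le e^{o(n)}$.*

*Proof.* This is the standard Lindelöf bound. Let $\omega$ run over the unitarized Frobenius eigenvalues. Point counting gives $|\sum\omega^k|\le\min(n,q^{k/2})$. For $0<\rho<1$ and $|u|=1$ we have $|1-u|\le\rho^{-1/2}|1-\rho u|$. Hence
$$\log\prod_\omega|1-\omega u|\le\frac n2\log\frac1\rho+\sum_{k\ge1}\frac{\rho^k}k\min(n,q^{k/2}).$$
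For fixed $\rho$ the last sum is $o(n)$. Now let $\rho\to1$. ∎

### 4.2. The sieve

**4.2.1. Proposition.** *Suppose $q>\gamma_r^2$, and put $\operatorname{tr}_\lambda(g)=q^{-n}\sum_{d\in\mathscr P_n}F_\lambda(d)$. There is $\delta>0$ such that $\operatorname{tr}_\lambda(g)\ll q^{-\delta n}$, uniformly for $\lambda_1\le r$, $l(\lambda)\le g$ and $|\lambda|>n/8$.*

*Proof.* We have
$$\operatorname{tr}_\lambda(g)=\sum_v\mu(v)A_v,\qquad A_v=q^{-n}\sum_{\deg d=n,\ v^2\mid d}F_\lambda(d),$$
where $v$ is monic and squarefree.

*Small $v$.* Let $S$ be the set of roots of $v$, and let $h_k=\dim H_c^{n+k}(X_n^S,\mathrm{IC}(\mathbb V_\lambda))$. Since $l(\lambda)>n/8r$, Proposition 3.2.4 and Lemma 3.3.1 give $h_k=0$ unless $n-k>\frac n{136r}-2$.

Choose $z$ with $\gamma_r<z<\sqrt q$. Then choose $\xi<1/z$ so close to $1/z$ that
$$\rho:=(z/\sqrt q)^{1/(136r)}\,(\xi z)^{-1}<1.$$
The trace formula and Proposition 3.1.3 give
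$$|A_v|\le\sum_kh_k\,q^{(k-n)/2}=\sum_kh_k\,z^{k-n}(z/\sqrt q)^{n-k}\ll\rho^n\,\Pi(\xi,1)^{2\deg v}.$$
Fix $\varepsilon>0$ with $\rho\,\big(q\,\Pi(\xi,1)^2\big)^\varepsilon<1$. The total contribution of $\deg v\le\varepsilon n$ is then exponentially small.

*Large $v$.* If $\deg v>\varepsilon n$ and $v^2\mid d$, then the powerful part $f$ of $d$ has degree greater than $2\varepsilon n$. A given $f$ belongs to at most $q^n/|f|$ polynomials $d$. Each such $d$ admits $2^{\omega(f)}$ choices of $v$, where $\omega(f)$ counts prime factors.

Choose $\eta>0$ with $y:=q^{\eta-1/2}<1/\gamma_r$. We use (3), Proposition 4.1.2, Lemma 4.1.3, and the inequality $1\le(|f|q^{-2\varepsilon n})^\eta$. They give
$$\sum_{\deg v>\varepsilon n}|A_v|\ll e^{o(n)}q^{-2\eta\varepsilon n}\prod_P\Big(1+\frac{2^{r+1}}{|P|}\sum_{k\ge2}\tau_k\,y^{k\deg P}\Big).$$
By Proposition 2.2.2 the inner sum is at most $y^{2\deg P-2}\,\Pi(y,1)$. As $y<1$, the product converges. ∎

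### 4.3. Asymptotics for moments

**4.3.1.** We recall three facts from [BDPW]. Put $\lambda^\dagger=(g-\lambda'_r,\dots,g-\lambda_1')$, and let $s_{\langle\lambda^\dagger\rangle}$ be given by the Weyl character formula for $\mathrm{Sp}(2r)$.

1. The limit $T_\lambda=\lim_g\operatorname{tr}_\lambda(g)$ exists, and by [BDPW, §§11.3, 12.2],
$$q^{-n}\sum_{d\in\mathscr P_n}\Lambda_d(t)=(t_1\cdots t_r)^g\sum_{\lambda_1\le r,\ l(\lambda)\le g}\operatorname{tr}_\lambda(g)\,s_{\langle\lambda^\dagger\rangle}(t^{\pm1}),$$
$$\mathcal Q(t;g)=(t_1\cdots t_r)^g\sum_{\lambda_1\le r}T_\lambda\,s_{\langle\lambda^\dagger\rangle}(t^{\pm1}).$$
2. The coefficient of $t^a$ in $q^{-n}\sum_d\Lambda_d(t)$ differs from its limit by $O(5^{|a|}q^{(|a|-n)/2})$ [BDPW, Proposition 11.2.11].
3. One has $T_\lambda\ll q^{-|\lambda|/5}$ [BDPW, Corollary 12.2.13].

**4.3.2.** *Proof of Theorem 1.1.4.* Subtract the two formulas in the first fact. By the Weyl dimension formula, $|s_{\langle\lambda^\dagger\rangle}|\ll(n+|\lambda|)^{r^2}$ on the unit torus. The number of $\lambda$ of a given size is polynomial in that size.

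If $|\lambda|\le n/8$, then the second fact, (3), and $5<q^{3/2}$ give $\operatorname{tr}_\lambda(g)-T_\lambda\ll q^{-n/4}$. If $|\lambda|>n/8$, bound $\operatorname{tr}_\lambda(g)$ by Proposition 4.2.1 and $T_\lambda$ by the third fact. The total is exponentially small in $n$. ∎

## 5. Short intervals

### 5.1. Weights

**5.1.1.** Fix $a\in\mathbf N^r$, and put $E=\bigotimes_i\wedge^{a_i}\mathbb V$ and $\kappa=\lceil h/p\rceil$. For an interval $I$ and a power $Q$ of $q$, let $S_Q(I)$ be the sum of the traces of $E$ over the squarefree $\mathbf F_Q$-points of $I$. Let $I_0=\{x^n+f:\deg f<h\}$.

**5.1.2. Proposition.** *As $Q\to\infty$ with all other data fixed,*
$$S_Q(I)-S_Q(I_0)=O(Q^{(h+\kappa+1)/2}).$$

*Proof.* Let $c_1,\dots,c_{n-h}$ be the coefficients fixed by $I$. Map $J=\mathbf A^1\times\mathbf A^h$ to $X_n$ by
$$(s,f)\longmapsto x^n+\sum_jc_js^{2j}x^{n-j}+f.$$
Let $\mathcal G$ be the pullback of $E$, extended by zero across the discriminant. Then $\mathcal G[h+1]$ is perverse.

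The action $u\cdot d=u^{2n}d(u^{-2}x)$ of $\mathbf G_m$ lifts to the universal curve, and it lifts to $J$ with positive weights. So $\mathcal G$ is equivariant, and its trace summed over $J(\mathbf F_Q)$ is $S_Q(I_0)+(Q-1)S_Q(I)$.

Let $\iota\colon I_0\to J$ be the fibre $s=0$. By the contraction lemma [Bra, Lemma 6], both $R\Gamma_c(I_0,\iota^!\mathcal G)$ and $R\Gamma_c(J,\mathcal G)$ equal the costalk of $\mathcal G$ at the origin.

We claim that the Gysin map
$$\iota^*\mathcal G(-1)[-2]\longrightarrow\iota^!\mathcal G$$
is an isomorphism near every $d\in I_0$ with $\deg\gcd(d,d')\le h$.

Up to shift and twist, $\mathcal G$ is a summand of the proper pushforward from $(\mathbf P^1)^{|a|}\times J$ of the Kummer sheaf of $\prod_jd(x_j)$. This sheaf is extended by zero from the locus where $d$ is squarefree and the product is a unit. So it suffices to prove the claim for this sheaf.

Étale locally, write $d=\prod_yd_y$, with one factor for each root $y$, of multiplicity $e_y$. If $p\nmid e_y$, write $d_y(x)=\tilde d_y(x-z_y)$, where the roots of $\tilde d_y$ sum to zero. If $p\mid e_y$, put $\tilde d_y=d_y$ and $z_y=0$.

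Up to units, the differential of $f\mapsto(\tilde d_y)_y$ is reduction modulo $\gcd(d,d')$. This is surjective on polynomials of degree less than $h$. Locally the Kummer sheaf depends only on the $\tilde d_y$, on $x_j-z_y$ for those $x_j$ near a root $y$, and on $1/x_j$ for those $x_j$ near infinity. Together with $s$, these functions define a smooth map, and the sheaf is pulled back from the coordinates other than $s$. Smooth base change proves the claim.

For $d=x^n+f$, the polynomial $\gcd(d,d')$ divides $nd-xd'=nf-xf'$, which has degree less than $h$. So the claim applies unless $nf=xf'$. That equation defines a subspace of dimension at most $\kappa$, and the cone $C$ of the Gysin map is supported on it.

Both $\iota^*\mathcal G[h]$ and $\iota^!\mathcal G[h+2]$ lie in ${}^pD^{\le0}$, the latter because $I_0$ is a Cartier divisor. Hence so does $C[h+2]$, and $H_c^k(C)=0$ for $k>h+\kappa+2$. It follows that
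$$H_c^{k-2}(I_0,\mathcal G)(-1)\cong H_c^k(J,\mathcal G)\qquad\text{for }k>h+\kappa+3.$$
In the remaining degrees, Deligne's bound applies to both sides. Therefore
$$S_Q(I_0)+(Q-1)S_Q(I)-Q\,S_Q(I_0)=O(Q^{(h+\kappa+3)/2}).$$
Dividing by $Q-1$ gives the result. ∎

### 5.2. Counting eigenvalues

**5.2.1.** *Proof of Theorem 1.1.8.* By the functional equation, it suffices to treat the coefficients of $t^a$ with all $a_i\le g$.

For squarefree $d$ and $k\le g$, let $N_k(d)$ count the solutions of $d=v^2+uw$ with $u,w$ monic, $\deg u=k$ and $\deg v<k$. Counting square roots of $d$ modulo prime powers shows that $N_k(d)$ is the coefficient of $\xi^k$ in
$$\mathcal L(\xi,\chi_d)\,\frac{1-q\xi^2}{1-q\xi}.$$
Moreover, the equation $Ad+A'd'=1$, with $\deg A<n-1$ and $\deg A'<n$, has one solution if $d$ is squarefree and none otherwise.

Hence $Q^{|a|/2}S_Q(I)$ is a sum of at most $n^r$ terms $\pm Q^j\,\#Y(\mathbf F_Q)$. Each $Y$ is cut out by $R\le(r+2)n$ equations of degree at most two in $N\le(\frac{3r}2+3)n$ variables. By [Katz, Theorem 12], the compactly supported Betti numbers of such a scheme sum to at most $3\cdot4^{N+R}$.

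It follows that
$$S_{q^m}(I)-S_{q^m}(I_0)=\sum\pm\,\alpha^m,$$
with at most $6n^r2^{(5r+10)n}$ terms, independent of $m$. Cancel terms of opposite sign. By Proposition 5.1.2, every remaining $\alpha$ satisfies $|\alpha|\le q^{(h+\kappa+1)/2}$.

Now take $m=1$. For any two intervals of length $q^h$, the sums $S_q$ differ by at most $12\,n^r2^{(5r+10)n}q^{(h+\kappa+1)/2}$. Average one of the two over the $q^{n-h}$ intervals that partition $X_n(\mathbf F_q)$. Then divide by $q^h$ and sum over the $n^r$ coefficients of $\Lambda_d(t)$. ∎
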